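\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{pro}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{ex}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\e}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Systematic Measures of Chaotic Networks]{Systematic Measures of Chaotic Networks: Entropy and Dimension of Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much information is carried by an arbitrary group of nodes in a chaotic network of ordinary differential equations with prescribed wiring. For every directed graph and almost every $C^r$ vector field compatible with it, $2\le r<\infty$, we compute the information dimension of every coordinate margin of every ergodic SRB measure that is chaotic on the sources of the graph. The answer is the value of a linear program built from the graph and the Lyapunov exponents. The same number governs the differential entropy of the margins under weak white noise, provided that the measure and its exponents are stable under the noise. The leading terms of degeneracy and complexity follow.
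\end{abstract}

\maketitle

\section{Introduction}

Complexity and degeneracy were introduced by Tononi, Sporns and Edelman \cite{TSE1,TSE2} to describe how information is shared among the parts of a biological network. Both are combinations of entropies of \emph{modules}, that is, of groups of nodes. For differential equation models they were defined in \cite{LDHKY} through the stationary measure $\mu_\e$ of a weak white noise perturbation, and their theory was developed by Li and Yi \cite{LY1,LY2}; see also \cite{JSY}. Assuming a strong Lyapunov function, Li and Yi bounded the differential entropy of $\mu_\e$ in terms of the Minkowski dimension of the global attractor. They obtained an equality when $\mu_\e$ is nearly uniform near the attractor, and conjectured such regularity, under suitable conditions, for systems with an SRB measure. To evaluate degeneracy or complexity in a chaotic network one needs the entropy of every margin, and the answer must take the wiring into account.

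For the whole system the natural candidate is the Lyapunov dimension of Kaplan and Yorke \cite{KY,FKYY}. It is always an upper bound \cite{DO,Le}. It is attained by SRB measures of surface diffeomorphisms \cite{Yo} and by sample measures of sufficiently random diffeomorphisms \cite{LeY2}, and it accounts for the increase of dimension in filtered chaotic signals \cite{Ba}. Networks raise two further difficulties.

First, the vector fields with a given incomplete wiring form a subspace of infinite codimension, on which the Kaplan--Yorke formula can be wrong. Gr\"oger and Hunt \cite{GH} studied two baker's maps with one-way coupling and showed that the formula holds typically for one direction of coupling and always fails for the other. They conjectured that it holds typically under two-way coupling, and that its failure is common among one-way coupled systems.

Second, a module is a fixed coordinate projection. The projection theorems of \cite{HK,SY} choose the observable at random after the measure is given, so they do not apply.

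We resolve both difficulties for arbitrary wiring. Let $V=\{1,\dots,n\}$, and fix for each node $i$ a set of inputs $N(i)\subset V$ containing $i$. Consider
\begin{equation}\label{ODE}
x_i'=f_i(x)=-x_i+g_i(x_{N(i)}),\qquad i\in V,
\end{equation}
where each $g_i$ is of class $C^r$ with bounded derivatives of orders $0,\dots,r$, and $r\ge2$ is a fixed integer. The decay term only ensures dissipation: on a bounded box, every $C^r$ vector field with this wiring has the form \eqref{ODE}. The noisy network is
\begin{equation}\label{SDE}
dX=f(X)\,dt+\e\,\sigma(X)\,dW_t,
\end{equation}
where $\sigma$ is $C^1$, bounded together with its derivative, and $\sigma\sigma^\top$ is uniformly positive definite. It has a unique stationary measure $\mu_\e$. We write $\mu_\e^I$ for its margin on a module $I\subset V$, and $\mathcal H$ for differential entropy.

Call $A\subset V$ \emph{closed} if $N(i)\subset A$ for all $i\in A$; the empty set is closed. The matrix $Df$ is block triangular, with one diagonal block for each strongly connected component $C$ of the wiring. Given an ergodic invariant measure $\mu$ of \eqref{ODE}, list the Lyapunov exponents of this block as $\lambda_j$, $j\in C$, in any order. With $\gamma(A)=\sum_{j\in A}\gamma_j$, define
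\begin{equation}\label{dI}
\begin{gathered}
\Gamma=\Big\{\gamma\in[0,1]^V:\ \sum_{j\in A}\gamma_j\lambda_j\ge0\ \text{ for every closed }A\Big\},\\
d(I)=\max_{\gamma\in\Gamma}\ \min_{A\text{ closed}}\big(\gamma(A)+|I\setminus A|\big).
\end{gathered}
\end{equation}
The constraints say that entropy produced in a component can fill contracting directions only in that component and downstream of it. A closed component is called a \emph{source}. We prove three kinds of results.

\begin{enumerate}
\item[a)] \emph{Dimension of modules} (Theorem \ref{main}). For almost every network with the given wiring, and every ergodic SRB measure $\mu$ having a positive exponent in each source, the margin of $\mu$ on every module $I$ has information dimension $d(I)$. No hyperbolicity or mixing is assumed.

\item[b)] \emph{Entropy of modules} (Theorems \ref{upper} and \ref{main}). For every network, if $\mu_\e$ converges to an ergodic measure $\mu$, then
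\[
\liminf_{\e\to0}\frac{\mathcal H(\mu^I_\e)}{\log\e}\ge|I|-d(I).
\]
For almost every network the limit exists and equals $|I|-d(I)$, provided that each source has a positive exponent and the exponents are stable under the noise.

\item[c)] \emph{Degeneracy and complexity} (Corollary \ref{dc}). If the wiring is strongly connected, however sparse, then $d(I)=\min(|I|,D)$, where $D$ is the Lyapunov dimension. In the equality case of b), and to leading order, the complexity is then the largest possible for the given joint entropy, and the degeneracy equals the complexity once the output has at least $D$ nodes.
\end{enumerate}

In particular, a) establishes for smooth networks the two phenomena conjectured in \cite{GH}, and it supplies the formula that replaces the one of Kaplan and Yorke when the latter fails.

The upper bound for the dimension refines the covering argument of \cite{DO,Le}. For the lower bound we add a random perturbation at all scales, as was done by Kaloshin and Hunt \cite{KH} and Tsujii \cite{Ts}. An orbit that does not return close to itself then behaves much like an orbit of the random systems of \cite{LeY2}, and the energy method of \cite{HK,SY} can be adapted to the margins. In a network, however, $f_i$ can be perturbed only on cylinders over $\R^{N(i)}$. We therefore need to know that distinct orbits look distinct from every node. Generic observability of networks was studied qualitatively by Joly \cite{Jo}; we prove a quantitative form.

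Section 2 contains definitions and preliminary facts. Section 3 proves the inequality in b). Observability is treated in Section 4 and concentration estimates in Section 5. The formulas are proved in Section 6.

\section{Preliminary}

We use the maximum norm on vectors and write $e_i$ for the coordinate vectors. The letter $c$ denotes positive constants that do not depend on the small scales and may change from line to line. The symbol $O(\e^\infty)$ means $O(\e^k)$ for every $k$. Throughout, $L=\log(1/\e)$.

\subsection{Wiring and Lyapunov exponents}

Write $j\to i$ if $j\in N(i)\setminus\{i\}$. Let $A(i)$ be the smallest closed set containing $i$. It is the same set $A(C)$ for all nodes of a component $C$, and it contains a source. If $A$ is closed, then $x_A$ solves an autonomous system.

Let $\varphi^t$ be the flow of \eqref{ODE}. Along any path $z(t)$, let $\Phi_C(t,s)$ be the propagator of $v'=D_Cf_C(z(t))v$, where $D_Cf_C$ is the diagonal block of $Df$. Let $\Lambda^C_k$ be the sum of the $k$ largest $\lambda_j$, $j\in C$. By triangularity, $\lambda_1,\dots,\lambda_n$ are the Lyapunov exponents of $\mu$. Thus, if $\mathcal J(B)$ is the product of those singular values of $B$ that exceed $1$,
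\begin{equation}\label{J}
\int\log\mathcal J(D\varphi^\ell)\,d\mu=\ell\sum_j\lambda_j^++o(\ell),\qquad \ell\to\infty .
\end{equation}
We call $\mu$ an \emph{SRB measure} if $h_\mu(\varphi^1)=\sum\lambda_j^+$. This is equivalent to absolute continuity along unstable manifolds \cite{LeY1}. Our hypothesis of chaos is:

\begin{itemize}
\item[{\bf H$^0$)}] $\Lambda_1^S>0$ for every source $S$.
\end{itemize}

Call $a\in[0,\infty)^V$ \emph{monotone} if $a_j\ge a_i$ whenever $j\to i$. Such a vector has a constant value $a_C$ on each component.

\begin{lem}\label{dual}
We have
\[
d(I)=\inf\Big\{\sum_j(a_j+m_j\lambda_j)^++\sum_{i\in I}(1-a_i)\Big\},
\]
where the infimum is over monotone $a\in[0,1]^V$ and monotone $m$.
\end{lem}

\begin{proof}
Superlevel sets of a monotone vector are closed. So $a$ is a convex combination, and $m$ a nonnegative combination, of indicators of closed sets. Hence the infimum over $(a,m)$ of $\sum_j\gamma_j(a_j+m_j\lambda_j)+\sum_{i\in I}(1-a_i)$ is $\min_A(\gamma(A)+|I\setminus A|)$ if $\gamma\in\Gamma$, and $-\infty$ otherwise. Maximize over $\gamma\in[0,1]^V$ and apply linear programming duality.
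\end{proof}

\subsection{Typical networks}

On each $\R^{N(i)}$ fix a smooth function $0\le\psi\le1$, supported in $\{|z|<1\}$ and equal to $1$ on $\{|z|\le3/4\}$. Set
\[
g^\omega_i(z)=\sum_{\rho\in2^{-\mathbb N}}\ \sum_{b\in\rho\Z^{N(i)}}\rho^{r+1/2}e^{-|b|}\Big(\omega^0_{i,\rho,b}+\sum_{k\in N(i)}\omega^k_{i,\rho,b}\frac{z_k-b_k}{\rho}\Big)\psi\Big(\frac{z-b}{\rho}\Big),
\]
where the coefficients are independent and uniform on $[-1,1]$. Denote their joint law by $\mathbf P$. The functions $g^\omega$ form a compact set in the $C^r$ norm.

A property holds for \emph{almost every network} if, for every $g$, it holds for $g+g^\omega$ with $\mathbf P$-probability one. This is the notion of prevalence \cite{HSY}, with an explicit probe measure.

Each term of the series is called a \emph{bump} of size $\rho$ at node $i$. Its \emph{support} and \emph{plateau} are the cylinders $|x_{N(i)}-b|\le\rho$ and $|x_{N(i)}-b|\le3\rho/4$. The bump \emph{at} $x$ is the one with $b$ nearest to $x_{N(i)}$. We will often use \emph{locality}: a solution that avoids the support of a bump is unchanged, and so is $Df$ along it, when the coefficients of that bump are changed.

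\subsection{Entropy and admissible families}

Let $[x]$ be the cube containing $x$ in the grid of side $\e$, and let $H$ be Shannon entropy. The \emph{information dimension} of the law of $U$ is $\lim_{\e\to0}H([U])/L$. Comparing the law of $[U]-[U']$ with the weights $(1+|k|)^{-n-1}$ gives
\begin{equation}\label{close}
H([U]\mid[U'])\le c+c\,\E\log(1+|U-U'|/\e).
\end{equation}

The next definition lets us treat SRB measures and noise together. Let $\mu$ be ergodic, and let $\e\to0$ along a sequence. Stationary continuous processes $X=X^\e$ are \emph{admissible} for $\mu$ if the following hold.
\begin{itemize}
\item[A1)] The law of $X(0)$ has a finite mean and converges weakly to $\mu$, and $\E\sup_{0\le t\le1}|X(t)-\varphi^t(X(0))|=O(\e)$.
\item[A2)] With $\Phi_C$ taken along $X$, for all $C$, $k$ and $K>0$,
\[
\liminf_{\e\to0}\frac1{KL}\E\log\|\wedge^k\Phi_C(KL,0)\|\ge\Lambda^C_k .
\]
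\item[A3)] The numbers $h_{\e,\ell}=H([X(\ell)]\mid[X(0)],[X(-\ell)],\dots)$ satisfy
\[
\liminf_{\ell\to\infty}\liminf_{\e\to0}h_{\e,\ell}/\ell\ge\sum\lambda_j^+.
\]
\end{itemize}
By \eqref{close}, nothing changes if $\e$ is altered by a bounded factor while $X$ is kept fixed. We may therefore take $\e$ to be a power of $2$. For white noise we use the following stability hypothesis.

\begin{itemize}
\item[{\bf H$^1$)}] Along the sequence considered, $\mu_\e$ converges weakly to an ergodic measure $\mu$, and the stationary solutions of \eqref{SDE} satisfy A2).
\end{itemize}

\begin{rem}
By subadditivity, A2) holds if the Lyapunov exponents of each $\Phi_C$ along the noisy path converge to those of $\mu$. It also holds if $\mu$ is carried by an attractor over which each $\Phi_C$ has a dominated splitting into lines. For convergence to the SRB measure of a hyperbolic attractor, see \cite{Ki}.
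\end{rem}

\begin{lem}\label{adm}
{\rm i)} If $\mu$ is an ergodic SRB measure, then $X(t)=\varphi^t(x)$, with $x$ of law $\mu$, is admissible.

{\rm ii)} If $\mu_\e$ converges to an ergodic measure, the stationary solutions of \eqref{SDE} satisfy {\rm A1)} and {\rm A3)}, and
\begin{equation}\label{diff}
\mathcal H(\mu_\e^I)=H([X_I(0)])+|I|\log\e+O(1).
\end{equation}
\end{lem}

\begin{proof}
i) A1) is clear and A2) follows from subadditivity. As the grids become finer, $h_{\e,\ell}\to h_\mu(\varphi^\ell)=\ell\sum\lambda_j^+$.

ii) A1) follows from the inequalities of Gronwall and Doob. Given $X(0)=x$, put $Y(t)=(X(t)-\varphi^t(x))/\e$. As $\e\to0$, $Y(\ell)$ converges in $L^2$, uniformly in $x$, to the Gaussian solution of the linearized equation. The noise on $[0,1]$ and on $[\ell-1,\ell]$ shows that its covariance is at least $c^{-1}(\mathrm{Id}+D\varphi^\ell(D\varphi^\ell)^\top)$, with $c$ independent of $\ell\ge2$. For small $\e$, every value of $[X(\ell)]$ therefore has conditional probability at most $c/\mathcal J(D\varphi^\ell(x))$. The Markov property and \eqref{J} give A3).

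The equation for $Y$ has uniformly Lipschitz coefficients, a drift vanishing at $0$, and bounded uniformly elliptic noise. For such equations the density of $Y(1)$ is at most $ce^{-|y|^2/c}$, with $c$ depending only on these bounds \cite{MPZ}. Hence $X_I(1)$ has differential entropy at least $|I|\log\e-c$ given $X(0)$. Conditioning also on $[X_I(1)]$ lowers this by $O(1)$, by \eqref{close}. So the differential entropy of $X_I(1)$ given $[X_I(1)]$ lies between $|I|\log\e-c$ and $|I|\log\e$, which is \eqref{diff}.
\end{proof}

\section{Entropy-dimension inequality}

The following bound holds for every network.

\begin{thm}\label{upper}
If $X$ satisfies {\rm A1)}, then $\limsup H([X_I(0)])/L\le d(I)$. In particular, if $\mu_\e$ converges to an ergodic measure, then
\[
\liminf_{\e\to0}\mathcal H(\mu_\e^I)/\log\e\ge|I|-d(I).
\]
\end{thm}

\begin{proof}
Take $a,m$ as in Lemma \ref{dual}. By continuity we may assume that $0<a_C<1$ and $m_C>0$, and that both vectors decrease strictly along edges between different components. Put
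\[
s_C(t)=a_C(L+t/m_C),\qquad -m_CL\le t\le0 .
\]
If $C'\subset A(C)\setminus C$, then $s_{C'}-s_C\ge L/c$ on this interval, because this holds at both ends.

Fix $\ell$. At the times $t\in\ell\Z\cap[-m_CL,0]$, record the grid cube of side $e^{-s_C(t)}$ containing $X_C(t)$. We bound the entropy of each record given those of earlier times. The first record of $C$, and each record with $s_C(t)\le\sqrt L$, contributes $O_\ell(1)$. These add up to $o(L)$.

For the other records put $h=e^{-s_C(t-\ell)}$. The previous records locate $X_C(t-\ell)$ to within $h$, and the remaining coordinates in $A(C)$ to within $o(h)$. They therefore place $\varphi^\ell_C(X(t-\ell))$ within $o(h)$ of a known translate of $hB[-1,1]^C$, where $B=D_C\varphi^\ell_C$ is evaluated at the recorded position. This set meets at most $c\,\mathcal J(e^{\ell a_C/m_C}B)$ cubes of the new grid, with $c$ independent of $\ell$. Moreover $\E|X(t)-\varphi^\ell(X(t-\ell))|=O_\ell(\e)=o(h)$. By \eqref{close} and weak convergence, the record contributes at most
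\[
\int\log\mathcal J\big(e^{\ell a_C/m_C}D_C\varphi_C^\ell\big)\,d\mu+c=\ell\sum_{j\in C}(a_C/m_C+\lambda_j)^++o(\ell).
\]
There are $m_CL/\ell+O(1)$ records of $C$. Given the records at time $0$, the entropy of $[X_I(0)]$ is at most $L\sum_{i\in I}(1-a_i)+O(1)$. Add these bounds, let $\e\to0$ and then $\ell\to\infty$, and apply Lemma \ref{dual}. The last assertion follows from \eqref{diff}.
\end{proof}

\section{Observability of typical networks}

From now on $g$ is fixed and $f$ is the vector field defined by $g+g^\omega$. Let $\K=[-R,R]^n$, where $R-1$ bounds all $|g+g^\omega|$. This cube is forward invariant. A change of the unit of time affects neither $d(I)$ nor admissibility. We choose the unit so that, for all $\omega$,
\begin{equation}\label{slow}
\sup_\K|f_i|,\quad\sup|\partial_jf_i|,\quad\sup|\partial_{jk}f_i|\ \le\ \frac1{100n^2}.
\end{equation}

An \emph{arc} is a solution $x:[0,1]\to\K$. Along an arc we consider three kinds of functions, each $1$-Lipschitz in $t$:
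\begin{itemize}
\item[(a)] $D_j(t)=|x_j'(t)|$;
\item[(b)] $D_j(t)=\dist(x_{N(j)}(t),y_{N(j)}(J))$, where $y$ is an arc and $J\subset[0,1]$ is a closed interval;
\item[(c)] $D_j(t)=\max_{k\in N(j)}|v_kx_j'-v_jx_k'|$, where $v'=Df(x)v$ and $|v|\le2$.
\end{itemize}
They measure motion, separation and infinitesimal separation as seen from node $j$. The first lemma shows that each of these is transmitted along the edges.

\begin{lem}\label{edge}
There are an integer $q_0=q_0(n,r)$ and a random number $\beta_0$, with $\mathbf P(\beta_0<\beta)=O(\beta^\infty)$, with the following property. For all $\beta\le\beta_0$, all edges $j\to i$ and all $x,y,J,v$, the set of times at which
\[
D_j\ge\beta,\qquad D_i\le\beta^{q_0},\qquad\text{and, in cases {\rm(b), (c)},}\quad|x_i'|,|x_j'|\ge\beta,
\]
has measure at most $\beta$.
\end{lem}

\begin{proof}
It suffices to show that, for $\beta$ a power of $2$, the assertion fails with probability $O(\beta^\infty)$. Put $\rho=\beta^{20(r+1)}$ and $\alpha=\beta^{q_0}$. Let $\tau=\rho^{r+1/2}\beta^8$ in cases (a), (b), and $\tau=\rho^{r-1/2}\beta^8$ in case (c).

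Cut $[0,1]$, and in case (b) also $J$, into $O(1/\beta)$ windows of length at most $\beta/4$. It is enough to bound the measure by $c\beta^4$ for each window, or pair of windows. On a window meeting the set we have $D_j,|x_j'|\ge\beta/2$, and also $|x_i'|\ge\beta/2$ in cases (b), (c).

\emph{Step 1. Reduction to an equation.} We show that, if $q_0$ is large, all but measure $\beta^4$ of the times in question satisfy $|E(t)|\le2\tau$, for a function $E$ given below. We use the following fact. If $|G''|\le B$ on a window and $B\ge1$, then
\begin{equation}\label{sub}
|\{|G|\le\alpha',\ |G'|\ge\tau\}|\le c\alpha'B/\tau^2 .
\end{equation}
This is seen by cutting the window into pieces of length $\tau/2B$.

In case (a), take $E=f_i(x(t))$.

In case (b), $y_{N(i)}$ comes within $\alpha$ of $x_{N(i)}$. As $f_i$ depends only on these coordinates, $|y_i'|\ge\beta/2$ on the window $J$. Define $s(t)\in J$ by $y_i(s(t))=x_i(t)$, on the interval where this is possible. Outside that interval our set has measure $O(\alpha/\beta)$. At the remaining times of the set,
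\[
|x_{N(i)}(t)-y_{N(i)}(s(t))|\le c\alpha/\beta,\qquad s'=f_i(x)/f_i(y\circ s)=1+O(\alpha/\beta^2).
\]
Apply \eqref{sub} to $G=x_j-y_j\circ s$, for which $|G''|\le c\beta^{-3}$. This gives the claim with $E=f_j(x(t))-f_j(y(s(t)))$.

In case (c), let $G=v_jx_i'-v_ix_j'$, so that $|G|\le D_i$. By \eqref{sub} the claim holds with
\[
E=G'=\sum_l\partial_lf_j(x)(v_lx_i'-v_ix_l')+\sum_l\partial_lf_i(x)(v_jx_l'-v_lx_j').
\]
Choose $k\in N(j)$ with $|v_kx_j'-v_jx_k'|\ge\beta/2$ on the window. The identity
\[
x_j'(v_kx_i'-v_ix_k')=x_i'(v_kx_j'-v_jx_k')+x_k'G
\]
shows that, at the times in question, the factor of $\partial_kf_j$ in $E$ has modulus at least $\beta^2$.

\emph{Step 2. Counting.} Suppose that the times retained in Step 1 have measure greater than $\beta^4$. Then some progression $(t_l)$ of step $h=10\rho/\beta$ in the window contains at least $N_0=\beta^4/h$ of them. The numbers $x_j(t_l)$ are $5\rho$-separated.

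Regard $E(t_l)$ as a Lipschitz function of a \emph{sample}. In the three cases the sample is the value at $t_l$ of $x$, of $(x,y\circ s)$, and of $(x,x',v)$. Arcs are bounded in $C^{r+1}$, and $(x,x',v)$ is bounded in $C^r$, uniformly in $\omega$. Consider the lists of samples produced by all progressions and by \emph{all} curves that obey these bounds and the above lower bounds on the windows. This family does not depend on $\omega$.

A bounded subset of $C^m[0,1]$ is covered by $\exp(c\zeta^{-1/m})$ uniform balls of radius $\zeta$ \cite{KT}. Use $(m,\zeta)=(r+1,\tau\beta)$ in cases (a), (b), and $(m,\zeta)=(r,\tau)$ in case (c). In each case $\zeta^{-1/m}\le\beta^6/\rho=o(N_0)$. Specifying the progression, and the domain of $s$, costs only a power of $\beta$. So the family contains $e^{o(N_0)}$ nonrandom lists that approximate every list to within $O(\tau)$.

Fix one of them. To the $l$-th sample attach a coefficient of the bump of size $\rho$ at $x(t_l)$. Take $\omega^0$ at node $i$ in case (a), $\omega^0$ at node $j$ in case (b), and $\omega^k$ at node $j$ in case (c). In case (c), keep only the samples where the factor of $\partial_kf_j$ has modulus at least $\beta^2/2$.

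The attached coefficient enters the $l$-th value of $E$ affinely, with slope at least $\tau\beta^{-6}/c$ in modulus. It enters no other value, by the separation of the samples and, in case (b), because $D_j\ge\beta/2$. Given the other coefficients, the events $|E|\le c\tau$ at the samples are thus independent, each with probability at most $c\beta^6$. There are at most $1/h$ samples. So $N_0$ or more of these events occur with probability at most $(c\beta^{-4}\beta^6)^{N_0}\le e^{-N_0}$. Summing over the lists and windows completes the proof.
\end{proof}

\begin{pro}\label{obs}
There is an integer $q=q(n,r)\ge2$ with the following property. Let $\beta\le\beta_0$ be small, let $i$ be a node, and let $x$ be an arc with $|x_S'(0)|\ge\beta$ for every source $S$. Then each of the following holds for all $t$ outside a set of measure $\beta^2$.
\begin{itemize}
\item[(a)] $\min_j|x_j'(t)|\ge\beta^q$.
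\item[(b)] Given an arc $y$: for all $s\in[0,1]$,
\[
|x_{A(i)}(t)-y_{A(i)}(s)|\ge\beta\quad\Longrightarrow\quad|x_{N(i)}(t)-y_{N(i)}(s)|\ge\beta^q .
\]
\item[(c)] Given a solution $v$ of the linearized equation on $A(i)$, with $|v(1)|=1$ and $\dist(v(1),\R x'_{A(i)}(1))\ge\beta$:
\[
\dist(v_{N(i)}(t),\R x'_{N(i)}(t))\ge\beta^q .
\]
\end{itemize}
\end{pro}

\begin{proof}
Let $j\in A(i)$ and $\alpha\le\beta_0$. Iterating Lemma \ref{edge} along a directed path from $j$ to $i$ gives
\begin{equation}\label{chain}
|\{D_j\ge\alpha,\ D_i<\alpha^{q_0^n}\}|\le n\alpha,
\end{equation}
where in cases (b), (c) only times with $\min_k|x_k'|\ge\alpha$ are counted.

At every time, each source has a node of speed at least $\beta/2$. By \eqref{chain} with $\alpha=\beta^5$, all speeds are at least $\beta_1=\beta^{5q_0^n}$ outside a set of measure $c\beta^5$. This proves (a). We discard that set.

For (b), cut the domain of $y$ into $O(1/\beta)$ intervals of length at most $\beta$. If the premise holds and $J$ is the interval containing $s$, then $D_j(t)\ge\beta/2$ for some $j\in A(i)$. Apply \eqref{chain} with $\alpha=\beta_1$ and sum over $j$ and $J$.

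For (c), extend $v$ to a solution on $V$ by zero data at $t=1$. Since $x'$ also solves the linearized equation, $\dist(v_{A(i)}(t),\R x'_{A(i)}(t))\ge\beta/2$ for all $t$. Suppose that $D_j(t)<\beta_1^3$ for all $j\in A(i)$. Then the ratios $v_k/x_k'$ differ by at most $\beta_1$ along each edge of the connected set $A(i)$. The distance is then at most $n\beta_1$, a contradiction. Now apply \eqref{chain} with $\alpha=\beta_1^3$, and note that $D_i\le\dist(v_{N(i)},\R x'_{N(i)})$.
\end{proof}

\section{Concentration of perturbed orbits}

An invariant measure depends on $\omega$ in an unknown way. We therefore first study orbits subject to random jumps whose law does not depend on $\omega$.

\subsection{Good paths}

Fix a small $\theta>0$, positive integers $K,\ell,M$, and a vector $(\lambda_j)$ with $K\Lambda_1^S\ge8n$ for every source. In this section $\lambda$ need not come from a measure; $\Gamma$ and $d(I)$ are still defined by \eqref{dI}. Put
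\[
T=\ell\lceil KL/\ell\rceil,\qquad\delta=\theta^2/K,\qquad\rho_0=\e^{4\delta}.
\]
Let $\rho_1$ be the largest power of $2$ not exceeding $\e^\theta$, and put
\[
\rho_2=\rho_1^{q+1},\qquad\rho_3=\rho_2^{2q},\qquad\rho_4=\rho_3^2,\qquad\rho_5=\rho_4^2 .
\]
We take $\theta$ small in terms of $n$ and $r$, so that in particular $\rho_5\ge\e^{1/4}$. We write $a\lesssim b$ if $a\le\e^{-c_0\theta}b$ for all small $\e$, where $c_0$ depends only on $n$ and $r$.

For an $\e$-cube $p$, let $Q_p$ be the law of the following right-continuous path $z$. The point $z(0)$ is uniform in $p$. The path follows the flow, except that at the times $j\ell$, $1\le j\le T/\ell$, it jumps by $\e\xi_j$. The $\xi_j$ are independent, with density proportional to $(1+|\xi|)^{-n-1}$. The path is \emph{good} if:
\begin{itemize}
\item[G1)] it stays in $\K$, and its jumps have total size at most $\e^{1/2}$;
\item[G2)] $\big|\log\|\wedge^k\Phi_C(t,s)\|-(t-s)\Lambda_k^C\big|\le\delta L$ for all $C$, $k$ and $0\le s\le t\le T$;
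\item[G3)] $|z_S(t)-z_S(s)|\ge\rho_1$ for all sources $S$ and all $s,t\in[0,T]$ with $|t-s|\ge1/2$.
\end{itemize}
It is \emph{very good} if G3) also holds on $[0,T+M]$. In the range where G3) holds, the pieces of the path between integer times are arcs with $|z_S'|\ge\rho_1$, so Proposition \ref{obs} applies to them.

The next three lemmas hold for every $\omega$.

\begin{lem}\label{duh}
Let $z$ be any path satisfying {\rm G2)}, and let $\Psi$ be the propagator of a matrix function within $c\rho_0$ of $D_Cf_C(z)$ on $[s,t]$. Then
\[
\|\wedge^k\Psi(t,s)-\wedge^k\Phi_C(t,s)\|=o(1)\,\|\wedge^k\Phi_C(t,s)\| .
\]
\end{lem}

\begin{proof}
Iterating Duhamel's formula bounds the left side by
\[
e^{(t-s)\Lambda_k^C}\e^{-\delta}\big(\exp(cT\rho_0\e^{-\delta})-1\big)\le cT\e^{2\delta}e^{(t-s)\Lambda_k^C}.
\]
The norm on the right side is at least $\e^\delta e^{(t-s)\Lambda_k^C}$.
\end{proof}

\begin{lem}\label{vol}
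Consider a measurable family of paths $z_{A(C)}$ on $[u,T]$, with the same vector field, the same jumps and the same coordinates in $A(C)\setminus C$. Suppose that they satisfy {\rm G2)} for $C$ on $[u,T]$ and stay within $c\rho_0$ of each other, and that $z_C(T)$ lies in a cube of side $d$. Then the points $z_C(u)$ fill a set of volume
\[
\lesssim\prod_{j\in C}\min\big(1,de^{-\lambda_j(T-u)}\big).
\]
\end{lem}

\begin{proof}
The product equals $d^ke^{-(T-u)\Lambda_k^C}$ for some $k$, and the case $k=0$ is trivial. Along one path of the family choose the largest $k\times k$ minor of $\Phi_C(T,u)$, with rows $P$ and columns $P'$.

The difference of two paths of the family is propagated by a matrix $\Psi$ as in Lemma \ref{duh}, obtained by averaging $D_Cf_C$ between them. The same is true of the derivative along any one path. The chosen minor of each such $\Psi$ has modulus at least $\e^\delta e^{(T-u)\Lambda_k^C}/c$. Hence the map $z_C(u)\mapsto(z_P(T),z_{C\setminus P'}(u))$ is injective on the family, with this lower bound for its Jacobian. Its image has volume at most $d^k$.
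\end{proof}

\begin{lem}\label{ret}
With $Q_p$-probability at most $\e^{\theta/K}$, the path satisfies {\rm G1), G2)} and $|z_S(t)-z_S(t')|\le3\rho_1$ for some source $S$ and some $t,t'\in[T/4,3T/4]$ with $t-t'\ge1/2$.
\end{lem}

\begin{proof}
Fix $S$ and the jumps, work in $\R^S$, and put $\chi=\Lambda_1^S$ and $m=\theta L$. By \eqref{slow}, $|z(t+u)-z(t'+u)|\le\rho_1^{3/4}$ for $0\le u\le3m$. If $t-t'<m$, use this repeatedly to replace $t-t'$ by a multiple of it in $[m,2m]$. After rounding, we obtain in all cases $s,s'\in\rho_0\Z$ with $s\ge T/4$, $s\ge s'+m$ and
\begin{equation}\label{rep}
|z(s+u)-z(s'+u)|\le\rho_0,\qquad0\le u\le m .
\end{equation}
Fix $s$, $s'$, and the index $i$ of the longest column of $\Phi_S(s+m,0)$.

Take two such paths whose difference $\Delta$ starts parallel to $e_i$, with $|\Delta(0)|\le\rho_0^2e^{-\chi s}$. Lemma \ref{duh} with $k=1$ and a continuity argument give $|\Delta|\le\rho_0$ on $[0,s]$. By \eqref{rep}, $|\Delta|\le3\rho_0$ on $[0,s+m]$. A second use of Lemma \ref{duh} gives $|\Delta(0)|\le e^{-\chi(s+m)}$.

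Cut each line of direction $e_i$ in $p$ into intervals of length $\rho_0^2e^{-\chi s}$, which is less than $\e$. The paths considered occupy a proportion at most $\rho_0^{-2}e^{-\chi m}$ of each interval. Summing over $S,s,s',i$ gives probability at most $cT^2\rho_0^{-4}\e^{8n\theta/K}\le\e^{\theta/K}$.
\end{proof}

Call a square matrix of size at most $n$ \emph{$\kappa$-diagonal} if its $i$-th column is $\kappa_i(e_i+w_i)$, with $\kappa_i\ge\kappa$ and $|w_i|\le1/(2n)$. These matrices form a convex set, and they satisfy $|Bs|\ge\kappa|s|/2$.

\subsection{Concentration on boxes}

We first show that good paths cannot gather in a box, even when the components are resolved at different scales.

\begin{pro}\label{box}
Let $\gamma\in\Gamma$. Outside an event of $\mathbf P$-probability $O(\e^\infty)$, the following holds for every $p$ and every product $\mathcal R$ of dyadic cubes $\mathcal R_C\subset\R^C$ with sides $d_C\in[\e,1]$:
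\[
Q_p(z\text{ is good},\ z(T)\in\mathcal R)\lesssim\prod_Cd_C^{\gamma(C)}.
\]
\end{pro}

\begin{proof}
Fix $p$ and $\mathcal R$, and call the right side $\pi$, so that $\pi\ge\e^n$. Take paths $z^1,z^2,\dots$ of law $Q_p$ whose initial points and jumps are independent of each other and of $\omega$. In the joint probability space, let $\mathcal E_m$ be the event that the first $m$ paths are good and end in $\mathcal R$. We prove that, for each fixed $m$,
\begin{equation}\label{mom}
\Pr(\mathcal E_m\cap\{\beta_0\ge\rho_1\})\le\e^{-c_0\theta}\pi\Pr(\mathcal E_{m-1}),
\end{equation}
with $c_0=c_0(n,r)$. Now $\Pr(\mathcal E_m)$ is the $m$-th moment of the quantity to be estimated. By \eqref{mom} and Markov's inequality, that quantity exceeds $\e^{-(c_0+1)\theta}\pi$ with probability $O(\e^{m\theta})$. As $m$ is arbitrary and only polynomially many $(p,\mathcal R)$ meet $\K$, the proposition follows.

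Write $y=z^m$. Call $t\in[0,T-3]$ \emph{fresh} for $C$ if $y_{A(C)}(t)$ is at distance at least $\rho_1$ from all the earlier curves $z^l_{A(C)}([0,T])$, $l<m$.

\emph{Labels.} Suppose that no time from $t_0$ on is fresh for $C$. At each of the times $t_0,\,t_0+\theta L,\,t_0+2\theta L,\dots$ up to $T-3$, record an earlier path, and an interval of the time grid $\rho_0\Z$ in which that path comes within $\rho_1$ of the current position of $y_{A(C)}$. Record also the $\rho_0$-cube containing $y_{A(C)}(\max(t_0,T-3))$. The number of such \emph{labels} is at most
\[
c\rho_0^{-n}(2mT/\rho_0)^{2K/\theta}\lesssim1 .
\]
Two paths of the same vector field that satisfy G1) and have the same label stay within $c\rho_0$ of each other on $[t_0,T]$, in the coordinates $A(C)$. Indeed, on each interval of length $\theta L$ both stay within $\rho_1^{1/2}$ of one orbit, up to a time shift of at most $\rho_0$.

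\emph{Case 1: some source $S$ has no fresh time.} Fix $\omega$, the earlier paths and the jumps of $y$. For each label apply Lemma \ref{vol} with $u=0$ and $d=1$. As $y_S(0)$ has density at most $\e^{-n}$, this case has conditional probability $\lesssim\e^{-n}e^{-\Lambda_1^ST}\le\pi$.

\emph{Case 2: every source has a fresh time.} A time that is fresh for a component is fresh for all components downstream of it. So every $C$ has fresh times, and if $t_C$ is their supremum, the vector $(T-t_C)$ is monotone.

Take a fresh time within $\rho_1$ of $t_C$. During the next $\rho_1$ units of time, $y_{A(C)}$ stays $\rho_1/2$ away from the earlier curves. Apply Proposition \ref{obs}(b), with $\beta=\rho_1/2$, against all arcs of $z^1,\dots,z^m$. The exceptional times have measure $O(T\rho_1^2)<\rho_1$. In view of G3), we obtain a time $u_C$ with $|u_C-t_C|\le\rho_1$ and the following property. For every $i\in C$, the point $y_{N(i)}(u_C)$ is $(\rho_1/2)^q$ away from the projections of the earlier curves, and from $y_{N(i)}(t)$ for $|t-u_C|\ge1/2$.

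Let $k_C=\lfloor u_C\rfloor$. For each $i\in C$ select the bump of size $\rho_2$ at node $i$ at the point $y(u_C)$, and call its constant coefficient $\omega_i$. Then:
\begin{itemize}
\item[i)] the earlier paths avoid all selected supports;
\item[ii)] $y$ meets the supports selected for $C$ only during $[k_C-1,k_C+2]$, and spends time at least $\rho_2$ on each of their plateaus.
\end{itemize}
The \emph{data} are the integers $k_C$, the selected bumps, and the labels from the times $k_C+2$ on. There are $\lesssim1$ possibilities.

Fix the data, all initial points and jumps, and all coefficients except $(\omega_i)_{i\in V}$. By locality, the event that $\mathcal E_{m-1}$ and i) hold does not depend on $(\omega_i)$, and on this event neither do the earlier paths. Assume that it occurs. Let $\mathcal F_C$ be the event that $y_{A(C)}$ satisfies G1), G2) and ii), has the prescribed label, and ends with $y_C(T)\in\mathcal R_C$. It depends only on $(\omega_i)_{i\in A(C)}$.

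Vary only $\omega_C=(\omega_i)_{i\in C}$, and take two values $\omega_C,\tilde\omega_C$ for which $\mathcal F_C$ holds. The two paths agree until time $\max(0,k_C-1)$. Their difference in $\R^C$ solves
\[
\Delta'=B(t)\Delta+\sum_{i\in C}(\omega_i-\tilde\omega_i)\psi_i(t)e_i .
\]
Here $B$ is an averaged Jacobian obeying \eqref{slow}, and $\psi_i\ge0$ has integral at least $\rho_2^{r+3/2}/c$ over $[k_C-1,k_C+2]$, by ii). So $\Delta(k_C+2)$ is the image of $\omega_C-\tilde\omega_C$ under a $\kappa$-diagonal matrix with $1/\kappa\lesssim1$. On $\mathcal F_C$, the vector $\omega_C$ is therefore a Lipschitz function of $y_C(k_C+2)$, with constant $\lesssim1$.

After time $k_C+2$ all these paths follow the vector field with $\omega_C=0$, and they have the same label. Lemma \ref{vol} and the inequality $\min(1,a)\le a^{\gamma_j}$ show that $\mathcal F_C$ has conditional probability
\[
\lesssim\prod_{j\in C}\big(d_Ce^{-\lambda_j(T-k_C)}\big)^{\gamma_j}.
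\]
Integrate over the $\omega_C$ in turn, downstream components first. The vector $(T-k_C)$ is within $2$ of a monotone vector and $\gamma\in\Gamma$. Hence $\sum_C\sum_{j\in C}\gamma_j\lambda_j(T-k_C)\ge-c$, and the product of the bounds is $\lesssim\pi$. Summing over the data proves \eqref{mom}.
\end{proof}

\subsection{Concentration of margins}

Fix a module $I$. Let $\mathcal B$ be a grid cube of side $\rho_5$, and let $1\le k\le M$. Define $\mathcal W_k(p,\mathcal B)$ as the $Q_p\otimes Q_p$-probability that two paths $x,y$ are very good, lie in $\mathcal B$ at time $T$, and satisfy
\begin{equation}\label{coll}
\min_i|f_i(x(T+k))|\ge\rho_2,\qquad|x_I(T+k)-y_I(T+k)|\le\e .
\end{equation}

\begin{pro}\label{marg}
Let $m=\lceil(2n+1)/\theta\rceil$. There is $c_1=c_1(n,r)$ such that, almost surely, for all small $\e$ and all $p,\mathcal B$, fewer than $m$ indices $k\le M$ satisfy $\mathcal W_k(p,\mathcal B)>\e^{d(I)-c_1\theta}$.
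\end{pro}

\begin{proof}
For two paths put $\Delta=y-x$ and $d_i=\max(\e,|\Delta_{A(i)}(T)|)$. Let $\mathcal W$ be the $Q_p\otimes Q_p$-integral of $\prod_{i\in I}(\e/d_i)$ over the good pairs with $|\Delta(T)|\le1$.

Write $d_i=\e^{a_i}$. The vector $a$ is monotone. If $\gamma$ is optimal in \eqref{dI}, the proof of Lemma \ref{dual} gives
\[
\sum_ja_j\gamma_j+\sum_{i\in I}(1-a_i)\ge d(I).
\]
For fixed $x$, sort the paths $y$ into $O(L^n)$ classes by the dyadic sizes of the $d_i$, and apply Proposition \ref{box} to each class. Thus $\mathcal W\lesssim\e^{d(I)}$ outside an event of probability $O(\e^\infty)$, and always $\mathcal W\le1$. We will show that, for $k_1<\dots<k_m$,
\begin{equation}\label{prod}
\int_{\{\beta_0\ge\rho_1\}}\prod_{l=1}^m\mathcal W_{k_l}(p,\mathcal B)\,d\mathbf P\le\e^{-c_0\theta m}\int\mathcal W^m\,d\mathbf P .
\end{equation}
For suitable $c_1$, Markov's inequality then shows that all $m$ factors exceed $\e^{d(I)-c_1\theta}$ with probability $O(\e^{m\theta})$. There are $O(\e^{-2n})$ relevant choices of $(p,\mathcal B,k_1,\dots,k_m)$, and $\e$ runs through powers of $2$. So the proposition follows from the Borel--Cantelli lemma.

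The left side of \eqref{prod} is the probability of an event involving $m$ independent pairs of paths. On $[T,T+M]$ all $2m$ paths are within $c\rho_5$ of each other.

\emph{Step 1. Selection of bumps.} Consider the pair $(x,y)$ with index $k=k_l$. Let $I'$ be the set of $i\in I$ with $d_i\ge\e/\rho_2^2$. For $i\in I'$, let $v^i$ solve the linearized equation on $A(i)$ along $x$, with value $\Delta_{A(i)}/|\Delta_{A(i)}|$ at time $T+k$. By \eqref{coll}, its $i$-th coordinate at that time is $O(\rho_2^2)$, while $|x_i'|\ge\rho_2$. Its distance from $\R x'_{A(i)}$ is therefore at least $\rho_2^2$.

Let $u\in[T+k-\frac12,T+k-\frac14]$ and let $S$ be a source. All the paths are very good and nearly coincide at time $u$. Hence $x_S(u)$ is $\rho_1/2$ away from all their positions up to time $T+k-1$. Also $|x_S(u)-x_S(t)|\ge\rho_1|u-t|/2$ for $t\in[T+k-1,T+k]$.

Apply Proposition \ref{obs}, with $\beta=\rho_1$ in (a) and $\beta=\rho_2^2$ in (b), (c). We can choose $u$ so that, for every $i\in I'$:
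\begin{itemize}
\item[i)] $x_{N(i)}(u)$ is $\rho_3$ away from the projections of all $2m$ paths up to time $T+k-1$;
\item[ii)] $|x_i'(u)|\ge\rho_2$, and $|x_{N(i)}(u)-x_{N(i)}(t)|\ge\rho_3$ whenever $t\in[T+k-1,T+k]$ and $|t-u|\ge\rho_2$;
\item[iii)] $\nu_i\cdot v^i_{N(i)}(u)\ge\rho_3$ for some Euclidean unit vector $\nu_i\perp x'_{N(i)}(u)$.
\end{itemize}
Select the bump of size $\rho_4$ at node $i$ at the point $x(u)$, with center $b_i$. Round $\nu_i$ and $x_{N(i)}(u)$ to points $\bar\nu_i$ and $\bar x_i$ of the grid of side $\rho_5$, and set
\[
h_i(z)=\bar\nu_i\cdot(z-\bar x_i)\,\psi((z-b_i)/\rho_4),\qquad z\in\R^{N(i)}.
\]
Moving the coefficients of this bump by $s_i$ in a suitable unit direction adds $s_i\alpha_ih_i$ to $f_i$, where $\alpha_i$ is comparable to $\rho_4^{r-1/2}$. The \emph{data} of the pair are $I'$ and the $b_i,\bar\nu_i,\bar x_i$. There are $\lesssim1$ possibilities, and they determine these directions.

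\emph{Step 2. Dependence on $s=(s_i)_{i\in I'}$.} Start from coefficients for which the pair satisfies i)--iii). Let $s$ range over the convex set on which all coefficients remain in $[-1,1]$. The two paths do not change before time $T+k-1$, and they change by $O(\rho_4^{5/2})$ up to time $T+k$.

By ii), the segment $[x(t),y(t)]$ meets the $i$-th support only when $|t-u|\le c\rho_4/\rho_2$. At those times $\bar\nu_i\cdot(z-\bar x_i)=O(\rho_4^2/\rho_2^2)$ on the segment, because $\nu_i$ is normal to the velocity. Hence, on the segment,
\[
\nabla h_i=\nu_i\,\psi((z-b_i)/\rho_4)+O(\rho_4/\rho_2^2).
\]
At the same times Gronwall's inequality gives $\Delta_{N(i)}(t)=d_i'\big(v^i_{N(i)}(u)+O(\rho_4/\rho_2)\big)$, where $d_i'$ is comparable to $d_i$. By iii), $(h_i(y)-h_i(x))/d_i$ is therefore the sum of a nonnegative function of integral at least $\rho_3\rho_4/c$ and an error of $L^1$ norm $O(\rho_4^2/\rho_2^3)=o(\rho_3\rho_4)$.

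The derivative $\zeta=\partial\Delta/\partial s_i$ vanishes at time $T+k-1$ and solves
\[
\zeta'=Df(y)\zeta+\big(Df(y)-Df(x)\big)\frac{\partial x}{\partial s_i}+\alpha_i\big(h_i(y)-h_i(x)\big)e_i .
\]
Divide the $j$-th coordinate by $d_j$. Since $d_{j'}\le d_j$ for $j'\in N(j)$, the entries of $Df(y)$ still obey \eqref{slow}. Row $j$ of $Df(y)-Df(x)$ is $O(d_j)$. So the middle term becomes
\[
O(|\partial x/\partial s_i|)=O(\alpha_i\rho_4^2/\rho_2)=o(\alpha_i\rho_3\rho_4).
\]
It follows that the derivative of the map $s\mapsto(\Delta_i(T+k)/d_i)_{i\in I'}$ is everywhere $\kappa$-diagonal, with $1/\kappa\lesssim1$. The map thus has a Lipschitz inverse with constant $\lesssim1$, and the values of $s$ satisfying \eqref{coll} have measure
\begin{equation}\label{one}
\lesssim\prod_{i\in I'}\frac\e{d_i}\lesssim\prod_{i\in I}\frac\e{d_i}.
\end{equation}

\emph{Step 3. Integration.} Fix the data of all pairs, their initial points and jumps, and the coefficients of all unselected bumps. By i), all paths avoid all selected supports up to time $T$. By locality, this event does not depend on the selected coefficients, and on it neither do goodness and the numbers $d_i$.

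Again by i), the $l$-th pair avoids the supports selected for later pairs up to time $T+k_l$. Its conditions are therefore independent of the coefficients of those bumps. Integrate over the bumps of the pairs $m,m-1,\dots,1$ in turn, using \eqref{one} and Fubini's theorem each time. Then integrate over the remaining variables and sum over the data. This gives \eqref{prod}.
\end{proof}

\section{Entropy-dimension relationship}

\subsection{Comparison with perturbed orbits}

Two lemmas transfer the estimates of Section 5 to an admissible family $X$. We use the standard inequality
\begin{equation}\label{rel}
P(\mathcal E)\le\frac{D(P\|Q)+\log2}{\log(1/Q(\mathcal E))},
\end{equation}
where $D(P\|Q)$ is relative entropy.

\begin{lem}\label{couple}
For every $\eta>0$ there is an integer $\ell$ with the following property. For all $K,M$ and small $\e$, the process $X$ can be coupled with a path $z$, which follows the flow except at the times $\ell,2\ell,\dots,T$, so that:
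\begin{itemize}
\item[i)] with probability tending to $1$, $|z-X|\le\e^{3/4}$ on $[0,T+M]$ and $z$ satisfies {\rm G1)};
\item[ii)] $\E|z(T+k)-X(T+k)|=O(\e)$ for $k\le M$;
\item[iii)] the law of $z$ given $p=[z(0)]$ has mean relative entropy at most $\eta T$ with respect to $Q_p$.
\end{itemize}
\end{lem}

\begin{proof}
Put $F=\varphi^\ell$ and $Y_j=X(j\ell)$. Let $R_j\ge1$ be the least number for which some point $Y_j'$ satisfies
\[
|Y_j'-Y_j|\le R_j\e,\qquad|F(Y_j')-Y_{j+1}|\le R_j\e,
\]
and choose $Y_j'$ measurably. We claim that
\begin{equation}\label{logR}
\limsup_{\e\to0}\E\log R_0=o(\ell).
\end{equation}

Let $w_k=X(k)-\varphi^1(X(k-1))$ and $Z=1+\sum_{k=1}^\ell|w_k|/\e$. Then $\E Z\le c\ell$ and $R_0\le e^\ell Z$. Moreover,
\[
Y_1=F(Y_0)+\sum_{k=1}^\ell D\varphi^{\ell-k}(\varphi^kY_0)w_k+O_\ell(\e^2Z^2).
\]
Given $\eta'>0$, let $U$ be the open set of points $x$ such that every vector $D\varphi^{\ell-k}(\varphi^kx)w$, with $1\le k\le\ell$ and $|w|\le1$, can be written as $DF(x)a+b$ with $|a|,|b|<e^{\eta'\ell}$.

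For large $\ell$ we have $\mu(U)>1-\eta'$. To see this, split $w$ along the Oseledets spaces of nonnegative and of negative exponents. Pull the first part back to time $0$ and push the second forward to time $\ell$. By Oseledets' theorem both are subexponential in $\ell$.

For small $\e$ we thus have $Y_0\in U$ and $Z\le\e^{-1/4}$ with probability at least $1-2\eta'$. On this event $R_0\le2e^{\eta'\ell}Z$. Hence $\E\log R_0\le3\eta'\ell+\log(c\ell)$, which proves \eqref{logR}.

Given $X$, choose $v_j$ independently and uniformly in $\{|v|\le1,\ |DF(Y_j)v|\le1\}$. This set has volume at least $1/(c\mathcal J(DF(Y_j)))$. Define $z(j\ell)=Y_j'+\e v_j$ for $0\le j\le j_*=T/\ell$. For small $\e$ the jumps $\e\xi_j$ of $z$ satisfy $|\xi_j|\le c(R_{j-1}+R_j)$. Here and below $c$ does not depend on $\ell$.

Since $\E R_j=O_\ell(1)$, assertion ii) follows from A1). The flow contracts the distance to $[1-R,R-1]^n$ at a fixed rate, so by stationarity $X(0)$ is at mean distance $O(\e)$ from that cube. Markov's inequality on $O(L)$ intervals now gives i).

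For iii), the differential entropy of $(z(j\ell))_{j\le j_*}$ is the sum of its differential entropy given $X$ and its mutual information with $X$. The first term is at least
\[
(j_*+1)\big(n\log\e-\E\log\mathcal J(DF(Y_0))-c\big).
\]
By \eqref{close}, the second is at least
\[
H([Y_0])+j_*h_{\e,\ell}-c(j_*+1)(1+\E\log R_0).
\]
Conditioning on $p$ subtracts $H(p)\le H([Y_0])+c(1+\E\log R_0)$. Under $Q_p$ the same vector has density $\e^{-n(j_*+1)}\prod_jc(1+|\xi_j|)^{-n-1}$ on $\{z(0)\in p\}$. The mean relative entropy is therefore at most
\[
(j_*+1)\big(\E\log\mathcal J(DF(Y_0))+c+c\,\E\log R_0\big)-j_*h_{\e,\ell}.
\]
By \eqref{J}, \eqref{logR} and A3), this is at most $\eta T$ if $\ell$ is large and $\e$ is small.
\end{proof}

\begin{lem}\label{good}
Assume {\bf H$^0$)} and $\beta_0>0$. In Section 5 use any vector $\tilde\lambda$ within $\delta/(4nK)$ of the exponents of $\mu$. Then, with probability tending to $1$, the path $z$ of Lemma \ref{couple} is very good and $\min_i|f_i(z(T+k))|\ge\rho_2$ for all $k\le M$.
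\end{lem}

\begin{proof}
Along $X$ put $a(s,t)=\log\|\wedge^k\Phi_C(t,s)\|-(t-s)\Lambda_k^C$, using the exponents of $\mu$. This function is subadditive and $|a(s,t)|\le c(t-s)$. Let $\eta'>0$. By Kingman's theorem and A1), there is $\ell'$ with $\E|a(0,\ell')|\le\eta'\ell'$ for small $\e$. Put
\[
U=c\ell'+\sum_{0\le j\le T/\ell'}|a(j\ell',(j+1)\ell')|.
\]
Then $\E U\le2\eta'T$, and
\[
a(0,T)-2U\le a(s,t)\le U,\qquad0\le s\le t\le T.
\]
By A2), the nonnegative variable $U-a(0,T)$ has mean at most $3\eta'T$. Hence $\sup|a(s,t)|/L\to0$ in probability. By Lemma \ref{duh}, $z$ satisfies G2) with probability tending to $1$.

This argument applies for every $K$ and $\ell$. Take any large $K'$ in place of $K$, and combine Lemma \ref{ret}, Lemma \ref{couple} with arbitrarily small $\eta$, and \eqref{rel}. With probability tending to $1$ we obtain $|X_S(t)-X_S(s)|\ge2\rho_1$ for all sources and all $s,t$ with $|t-s|\ge1/2$ in a given interval of length $K'L/3$. By stationarity this holds on $[0,T+M]$. So $z$ is very good.

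In particular, Proposition \ref{obs}(a) with $\beta=\rho_1$ applies to the arc starting at $X(0)$, with probability tending to $1$. Averaging over $t\in[0,1]$ and using A1) and stationarity, we get $\min_i|f_i(X(0))|\ge\rho_1^q/2$ with probability tending to $1$. The last assertion follows.
\end{proof}

\subsection{Entropy and dimension of modules}

We can now prove the main theorem.

\begin{thm}\label{main}
Fix any wiring and any integer $r\ge2$. For almost every network \eqref{ODE}, the following hold for all modules $I\subset V$.
\begin{itemize}
\item[i)] If $\mu$ is an ergodic SRB measure satisfying {\bf H$^0$)}, then its margin on $I$ has information dimension $d(I)$.
\item[ii)] For every noise matrix $\sigma$, if {\bf H$^0$)} and {\bf H$^1$)} hold, then
\[
\lim_{\e\to0}\frac{\mathcal H(\mu_\e^I)}{\log\e}=|I|-d(I).
\]
\end{itemize}
\end{thm}

\begin{proof}
Almost surely $\beta_0>0$, and Proposition \ref{marg} holds for all $I,K,\ell,M$ and all rational $\theta$ and $\lambda$ allowed in Section 5. Fix such an $\omega$. By Lemma \ref{adm} and Theorem \ref{upper}, it suffices to prove
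\begin{equation}\label{goal}
\liminf_{\e\to0}H([X_I(0)])/L\ge d(I)
\end{equation}
for every family $X$ that is admissible for a measure satisfying {\bf H$^0$)}.

Let $\eta>0$ be small. Choose the parameters in the following order:
\begin{itemize}
\item a rational $\theta$, small in terms of $\eta,n,r$;
\item $M\ge m/\eta$, with $m$ as in Proposition \ref{marg};
\item $K$ with $K\Lambda_1^S\ge8n$ for all sources;
\item rational $\tilde\lambda_j\in[\lambda_j,\lambda_j+\delta/(4nK)]$;
\item $\ell$ and $z$ from Lemma \ref{couple}, with $\eta^2/K$ in place of $\eta$.
\end{itemize}
Increasing the exponents enlarges $\Gamma$. So Proposition \ref{marg} for $\tilde\lambda$ remains true with the original value of $d(I)$.

Call $(p,\mathcal B,k)$ \emph{exceptional} if $\mathcal W_k(p,\mathcal B)>\e^{d(I)-c_1\theta}$. For a path $z$, take $p\ni z(0)$ and $\mathcal B\ni z(T)$. By averaging, there is a nonrandom $k\le M$ for which the triple of the coupled path is exceptional with probability at most $m/M\le\eta$.

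Put $Y=[z_I(T+k)]$. Let $\mathcal Y$ be the set of values that $Y$ takes with probability at least $\e^{d(I)-\eta}$, so that $|\mathcal Y|\le\e^{\eta-d(I)}$. Let $\mathcal E$ be the set of very good paths such that $\min_i|f_i(z(T+k))|\ge\rho_2$, the triple is not exceptional, and $Y\in\mathcal Y$. For every $p$ and $\mathcal B$, the Cauchy--Schwarz inequality gives
\[
Q_p(\mathcal E,\ z(T)\in\mathcal B)^2\le|\mathcal Y|\,\e^{d(I)-c_1\theta}\le\e^{\eta-c_1\theta}.
\]
Only $c\rho_5^{-n}\lesssim1$ cubes $\mathcal B$ meet $\K$. By the choice of $\theta$, we get $Q_p(\mathcal E)\le\e^{\eta/4}$ for every $p$.

By \eqref{rel} and Lemma \ref{couple} iii), the coupled path lies in $\mathcal E$ with probability at most $5\eta$ for small $\e$. Together with Lemma \ref{good}, this gives $\Pr(Y\in\mathcal Y)\le7\eta$. Hence
\[
H(Y)\ge(1-7\eta)(d(I)-\eta)L .
\]
By Lemma \ref{couple} ii), \eqref{close} and stationarity, $H([X_I(0)])\ge H(Y)-O(1)$. Letting $\e\to0$ and then $\eta\to0$ proves \eqref{goal}.
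\end{proof}

\begin{ex}
Let a source $\{1,2,3\}$ drive a component $\{4,5\}$.

Suppose that their exponents are $(1,0,-2)$ and $(1,-4)$. Then $d(V)=15/4$, attained at $\gamma=(1,1,\frac12,1,\frac14)$. The Lyapunov dimension is $4$, and this would be the value of $d(V)$ for the same exponents if a single feedback edge were present.

Suppose instead that the exponents are $(1,0,-4)$ and $(-\frac12,-\frac12)$. Then $d(\{1,2,3\})=9/4$, $d(\{1,2,3,4\})=25/8$ and $d(V)=4$. So the dimension of a module is in general smaller than the obvious bounds $d(A)+|I\setminus A|$ given by the closed subnetworks.
\end{ex}

\subsection{Degeneracy and complexity}

For disjoint modules $J,J'$, the mutual information is
\[
MI(J;J')=\mathcal H(\mu_\e^J)+\mathcal H(\mu_\e^{J'})-\mathcal H(\mu_\e^{J\cup J'}).
\]
Let $I$ be an input module and $O$ a disjoint output module, and put $w_J=\frac12\binom{|I|}{|J|}^{-1}$. Following \cite{LDHKY,LY2}, define complexity and degeneracy by
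\begin{align*}
\mathcal C_\e&=\sum_{J\subset I}w_J\,MI(J;I\setminus J),\\
\mathcal D_\e&=\sum_{J\subset I}w_J\big(MI(J;O)+MI(I\setminus J;O)-MI(I;O)\big)^+ .
\end{align*}

\begin{cor}\label{dc}
In the situation of Theorem \ref{main} {\rm ii)},
\[
MI(J;J')/L\to d(J)+d(J')-d(J\cup J').
\]
So $\mathcal C_\e/L$ and $\mathcal D_\e/L$ have limits determined by the wiring and the exponents. If the wiring is strongly connected and $D$ is the Lyapunov dimension of $\mu$, then $d(J)=\min(|J|,D)$ for every module $J$, and
\[
\lim_{\e\to0}\frac{\mathcal C_\e}{L}=\sum_{k=0}^{|I|}\min(k,D)-\frac{|I|+1}{2}\min(|I|,D).
\]
This limit is positive exactly when $|I|>D$. If moreover $|O|\ge D$, then $\mathcal D_\e/L$ has the same limit.
\end{cor}

\begin{proof}
The first assertion follows from Theorem \ref{main}. For a strongly connected wiring the only closed sets are $\emptyset$ and $V$. The maximum of $\gamma(V)$ over $\Gamma$ is obtained by filling the largest exponents first, and this is the definition of $D$. The formula for $\mathcal C_\e$ follows by summation. Its terms $\min(k,D)+\min(|I|-k,D)-\min(|I|,D)$ are nonnegative. They all vanish if $|I|\le D$, and the term $k=1$ is positive otherwise. If $|O|\ge D$, then $MI(J;O)/L\to d(J)$ for every $J\subset I$, which gives the last assertion.
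\end{proof}

\begin{rem}
For any measure, the dimension of a margin on $J\subset I$ is at most $|J|$ and at most the dimension of the margin on $I$. A typical strongly connected chaotic network attains the smaller of these bounds for all $J$ at once. To leading order it therefore maximizes complexity at given joint entropy. The same entropy profile was identified by Buzzi and Zambotti \cite{BZ} for approximate maximizers of complexity among finite-valued systems.
\end{rem}

\begin{rem}
The stability hypothesis {\bf H$^1$)} is assumed here, and it is used only for the equality under white noise. The proof needs finite $r$, so that a bump of size $\e^\theta$ has amplitude $\e^{O(\theta)}$. Sources at rest or in periodic motion are not covered.
\end{rem}

\end{document}
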